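\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,dsfont}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\1}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\negl}{O(\lambda^{-\infty})}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title[Density of states of random Schr\"odinger operators]{Complete asymptotic expansion of the density of states for random Schr\"odinger operators in dimension two and higher}
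\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the integrated density of states of the continuum Anderson model
$$
H_\omega=-\Delta+V_0+\sum_{n\in\Z^d}\omega_n u(\cdot-n),\qquad d\geq2,
$$
has a complete asymptotic expansion at high energy. So does the expected spectral function, on and off the diagonal. Here $V_0$ is smooth and periodic, $u\geq 0$ is a smooth bump whose translates cover $\R^d$, and the $\omega_n$ are independent with, for example, a uniform distribution. There is no restriction on the strength of the disorder. The main step shows that, at energy $\la^2$, the averaged propagator is $\negl$ from time $\la^{1+\delta}$ up to any power of $\la$.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq 2$ and
$$
H_\omega:=-\Delta+V_\omega\ \text{ on }L^2(\R^d),\qquad V_\omega:=V_0+\sum_{n\in\Z^d}\omega_nu_n,\qquad u_n:=u(\cdot-n),
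$$
where $V_0\in C^\infty(\R^d;\R)$ is $\Z^d$-periodic and
\begin{equation}\label{e:u}
u\in C_c^\infty(\R^d),\qquad u\geq0,\qquad \sum_nu_n\geq c_0>0.
\end{equation}
The $\omega_n$ are independent real random variables with a common law $\mu$, and we assume that
\begin{equation}\label{e:mu}
\supp\mu\text{ is compact},\qquad \mu\geq c\,\1_{I_0}(t)\,dt\ \text{ for some $c>0$ and some open interval $I_0\neq\emptyset$}.
\end{equation}
Write $e_\omega(E;x,y)$ for the kernel of $\1_{(-\infty,E]}(H_\omega)$, and $e^0(E;x,y)$ for that of $\1_{(-\infty,E]}(-\Delta)$. The integrated density of states is
$$
N(E):=\int_{[0,1]^d}\E\, e_\omega(E;x,x)\,dx.
$$
At its points of continuity, it is the almost sure limit of the number of eigenvalues below $E$ per unit volume in large boxes~\cite{PF}. Define the heat coefficients of $H_\omega$ by $k_0=1$ and
\begin{equation}\label{e:heat}
k_j(x,y):=\int_0^1t^{j-1}\big[(\Delta_x-V_\omega(x))k_{j-1}\big](y+t(x-y),y)\,dt.
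\end{equation}
On the diagonal, $k_1=-V_\omega$ and $k_2=\frac12V_\omega^2-\frac16\Delta V_\omega$.

\begin{theorem}\label{t:ids}
Suppose that~\eqref{e:u} and~\eqref{e:mu} hold. Then for every $J$, as $E\to\infty$,
$$
N(E)=\sum_{j=0}^{J-1}\frac{\int_{[0,1]^d}\E\,k_j(x,x)\,dx}{(4\pi)^{d/2}\,\Gamma(\frac d2+1-j)}\,E^{\frac d2-j}+O(E^{\frac d2-J}).
$$
\end{theorem}

When $d$ is even the series terminates. For instance, in the plane
$$
N(E)=\frac1{4\pi}\Big(E-\int_{[0,1]^2}\E V_\omega\,dx\Big)+O(E^{-\infty}).
$$
In every dimension $d\ge 2$ we also obtain a two-sided Wegner estimate, with the sharp constant, on all polynomial scales. Indeed, if $N_0$ is the integrated density of states of $-\Delta$, then for each $K$,
$$
N(E+\eta)-N(E)=\eta N_0'(E)(1+O(E^{-1})),\qquad E^{-K}\leq\eta\leq1.
$$

Theorem~\ref{t:ids} follows from the corresponding statement for the spectral function.

\begin{theorem}\label{t:spectral}
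Suppose that~\eqref{e:u} and~\eqref{e:mu} hold. Then for all $J$ and $R$, uniformly for $|x-y|\leq R$,
$$
\E\,e_\omega(E;x,y)=\sum_{j=0}^{J-1}\E\,k_j(x,y)\,\partial_E^je^0(E;x,y)+O(E^{\frac{d-J}2}),\qquad E\to\infty.
$$
\end{theorem}

The estimate behind both theorems concerns long times.

\begin{theorem}\label{t:propagator}
Suppose that~\eqref{e:u} and~\eqref{e:mu} hold. Let $\chi\in C_c^\infty((\frac14,4))$, $0<\delta<1$, and $K\geq2$. Then
$$
\sup_{\la^{1+\delta}\leq|t|\leq\la^K}\big\|\E[e^{-itH_\omega}]\,\chi(-\Delta/\la^2)\big\|_{L^2\to L^2}=\negl.
$$
\end{theorem}

\begin{remark}
Fermi's golden rule predicts a scattering time of order $\la$, so we expect the lower limit on $|t|$ to be optimal up to $\delta$. Condition~\eqref{e:mu} allows $\mu$ to have atoms, but it excludes Bernoulli variables. We make no claim about $e_\omega(E;x,x)$ for an individual $\omega$.
\end{remark}

Complete expansions of the spectral function go back to Popov--Shubin and Vainberg~\cite{PoSh,Va} for compactly supported potentials. Parnovski and Shterenberg proved them for periodic and many almost periodic potentials, first for $N(E)$~\cite{PS12} and then for the spectral function~\cite{PS16}. They conjectured that the expansion on the diagonal holds whenever the potential is bounded with all derivatives. In dimension one, Galkowski~\cite{Ga} treated symbolic perturbations of almost periodic potentials, and Galkowski--Parnovski--Shterenberg~\cite{GPS} then proved the conjecture. Their result covers the one-dimensional case of our model. Theorem~\ref{t:spectral} establishes the conjectured expansion, in expectation, for the Anderson model in all remaining dimensions. That the coefficients of such an expansion must be heat invariants is due to Korotyaev--Pushnitski~\cite{KP}.

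To our knowledge, no complete expansion was previously available for this model when $d\geq2$. The leading term is classical~\cite{PF,LMW}, and the min--max principle gives the remainder $O(E^{d/2-1})$. Regularity results for $N$ include Wegner estimates~\cite{CHK}, smoothness in the localized regime~\cite{DKM} and, on the lattice, bounds that are uniform in the coupling for a dense set of laws~\cite{FH}. The works closest in spirit to Theorem~\ref{t:propagator} are~\cite{Po,ESY,BDH}. They concern weak coupling at fixed energy, and reach scales modestly beyond the kinetic one. The recent preprint~\cite{OA} on absolutely continuous spectrum concerns the weakly coupled lattice model. We use none of these results, and we need no information about the spectral type of $H_\omega$.

\subsection{Discussion of the proof}
As in~\cite{Ga,GPS}, we recover the spectral function from a propagator. A complete expansion at energy $\la^2$ requires control up to times $\la^K$, for every $K$. In the earlier works this is possible because waves do not come back. In a random potential with $d\geq2$, the direction of motion is expected to diffuse, and waves should come back many times. We do not try to follow them. We show that their contribution averages to zero. The argument has three parts.

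First, we move the variables $\omega_n$ to $\omega_n-is$, with $s$ slightly smaller than $\la^{-1}$. This makes the potential absorbing. Such deformations are familiar from the Lloyd model and from large disorder~\cite{Ll,CFS}. Moving $m$ variables costs a factor $e^{Cs^2m}$, so we cannot move them all. However, in unit time a wave packet meets only about $\la$ sites, and moving these gains $e^{-cs}$ at the smaller cost $e^{Cs^2\la}$.

Second, we fix a direction $v$ and cut space into slabs orthogonal to $v$. A part of a trajectory on which $v\cdot x$ is monotone contributes a product of independent matrices, one for each slab. (A similar structure underlies the Markov approximation for waves in random media~\cite{Ta}.) Different parts may meet the same sites, so we take their tensor product and average slab by slab. In each row of the tensor product we move only the variables that this row sees. The result is exponential decay in the total length, with a polynomial loss at each turning point of $v\cdot x$.

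Third, we suppress turning points by adding damping near $v\cdot\xi=0$. Typical potentials change the momentum slowly, so weak damping suffices. Its average over $v$ is smaller than the decay rate obtained from the slabs, and Hadamard's three lines theorem then allows us to remove it.

Section~\ref{s:prelim} replaces the propagator by a matrix, and \S\ref{s:typical} shows that the momentum changes slowly. The three parts above occupy \S\S\ref{s:deform}--\ref{s:decay}. The theorems are deduced in \S\ref{s:completion}.

\section{Preliminaries}\label{s:prelim}
\subsection{Conventions}
By modifying $V_0$, we may assume that $\E\omega_n=0$. Fix $K\geq2$ and put
$$
r:=\la^\e,\qquad M:=r^A,\qquad s:=\la^{-1}r^{-d}.
$$
We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\leq r^CY$ with an exponent $C$ that depends only on $d$. Finitely many such exponents occur, and we take $A=A(d)\geq2d+2$ larger than twice each of them. Thus $X\lesssim Y$ implies $|X|\leq M^{1/2}Y$. We then take any $\e>0$ such that $M^{100d}\leq\la$.

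All statements are for $\la$ sufficiently large. Constants are independent of $\la$, of the configuration $\omega$, of a time step $\sigma\in[1,2]$, and of a direction $v\in\mathbb S^{d-1}$. All potentials, including complex ones, range over a bounded subset of $C_b^\infty(\R^d)$.

We use the following consequence of the semiclassical functional calculus~\cite[Chapter 8]{DS}. If $H=-\Delta+V$ with $V$ real, $\chi_0,\chi_1\in C_c^\infty(\R)$, and $\chi_1\equiv1$ near $\supp\chi_0$, then for every $N$,
\begin{equation}\label{e:calculus}
(1-\chi_1(-\Delta/\la^2))\chi_0(H/\la^2),\quad(1-\chi_1(H/\la^2))\chi_0(-\Delta/\la^2)\quad\text{are}\quad\negl_{H^{-N}\to H^N}.
\end{equation}

\begin{lemma}\label{l:schwartz}
Let $V(t,x)$ be complex valued and bounded with all $x$-derivatives. On bounded time intervals, the solution operator of $i\partial_tf=(-\Delta+V)f$ is bounded on each $H^N$ and on the Schwartz space, with bounds depending only on those for $V$.
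\end{lemma}
\begin{proof}
The commutator of $x^\alpha\partial^\beta$ with $-\Delta+V$ is a combination, with bounded coefficients, of operators $x^{\alpha'}\partial^{\beta'}$ with $|\alpha'|\le|\alpha|$ and $|\alpha'|+|\beta'|\leq|\alpha|+|\beta|$. Apply Gr\"onwall's inequality.
\end{proof}

\subsection{Wave packets}
Let $\Lambda:=\Z^d\times\pi\Z^d$, and write its points as $a=(x_a,\xi_a)$. Choose $\phi$ with $\hat\phi\in C_c^\infty((-\pi,\pi)^d;\R)$ and $\sum_{\xi\in\pi\Z^d}\hat\phi(\cdot-\xi)^2=1$. Put
$$
\phi_a(x):=e^{i\xi_a\cdot(x-x_a)}\phi(x-x_a),\qquad \mc Jf:=(\langle f,\phi_a\rangle)_{a\in\Lambda}.
$$
By Parseval's identity for Fourier series, $\mc J:L^2\to\ell^2(\Lambda)$ is an isometry. More generally,
\begin{equation}\label{e:multiplier}
\mc J^*\diag(g(\xi_a))\mc J=\sum_{\xi\in\pi\Z^d}g(\xi)\hat\phi(D-\xi)^2.
\end{equation}
Define
$$
\bU[V]:=\mc Je^{-i\sigma(-\Delta+V)}\mc J^*,\qquad\Phi(x,\xi):=(x+2\sigma\xi,\xi),\qquad\mc A:=\{a\in\Lambda:\tfrac\la2\leq|\xi_a|\leq2\la\},
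$$
and let $\ell_a$ be the segment from $x_a$ to $x_a+2\sigma\xi_a$. Part (i) of the next lemma is a standard fact about Gabor matrices; see~\cite{CGNR}.

\begin{lemma}\label{l:packets}
\textup{(i)} $|\bU[V]_{ba}|\leq C_N\langle b-\Phi a\rangle^{-N}$ for all $N$.

\textup{(ii)} If $V_1=V_2$ within distance $r/2$ of $\ell_a$, then $\bU[V_1]_{ba}-\bU[V_2]_{ba}=\negl$.

\textup{(iii)} Suppose that $|\int_0^t(V_1-V_2)(x+2t'\xi)\,dt'|\leq\eta$ for all $x$, all $|\xi|\geq\la/2$ and all $0\leq t\leq2$. Then $\|(\bU[V_1]-\bU[V_2])\1_{\mc A}\|\lesssim\eta+\negl$.
\end{lemma}
\begin{proof}
We pass to the frame moving with $a$ by writing a solution as
$$
e^{i\xi_a\cdot(x-x_a)-it|\xi_a|^2}f(t,x-x_a-2t\xi_a).
$$
Then $f$ solves the Schr\"odinger equation with potential $V(x+x_a+2t\xi_a)$. When $f(0)=\phi$, Lemma~\ref{l:schwartz} shows that $f(t)$ stays in a bounded set of Schwartz functions. This gives (i) and, by Duhamel's formula, (ii).

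For (iii), let $a\in\mc A$ and $|b-\Phi a|\leq r$. Duhamel's formula gives
$$
|\bU[V_1]_{ba}-\bU[V_2]_{ba}|=\Big|\int_0^\sigma\!\!\int(V_1-V_2)(x+x_a+2t\xi_a)f_1\bar f_2\,dx\,dt\Big|,
$$
where $f_1$ and $f_2$ solve the equations for $V_1$ and $\bar V_2$ in the frame of $a$, with $f_1(0)=\phi$ and $\|f_2(\sigma)\|_{H^2}\leq Cr^2$. Hence $f_1\bar f_2$ and $\partial_t(f_1\bar f_2)$ are $O(r^2)$ in $L^1(dx)$. An integration by parts in $t$ bounds the integral by $Cr^2\eta$. Now use (i) and Schur's test.
\end{proof}

\subsection{The discrete propagator}
For $a,b\in\mc A$, we call $a\to b$ a \emph{step} if $|b-\Phi a|\leq r$. A \emph{path} is a sequence of consecutive steps. Given a bounded complex sequence $\omega$, let $\omega^a$ be equal to $\omega$ at the sites within distance $r$ of $\ell_a$, and zero elsewhere. Define a matrix $W=W(\omega)$ on $\ell^2(\mc A)$ by
$$
W_{ba}:=\bU[V_{\omega^a}]_{ba}\ \text{ if $a\to b$ is a step},\qquad W_{ba}:=0\ \text{ otherwise}.
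$$
Column $a$ of $W$ is an entire function of the $O(\la r^{d-1})$ variables $\omega_n$ within distance $r$ of $\ell_a$. These sites, and the points $x_b$ with $a\to b$, lie within $9\la$ of $x_a$.

\begin{lemma}\label{l:W}
We have $W=\1_{\mc A}\bU[V_\omega]\1_{\mc A}+\negl$ in operator norm. In particular, $\|W\|\leq1+\negl$ if $\operatorname{Im}\omega_n\leq0$ for all $n$. If $\omega$ is real, $\chi\in C_c^\infty((\frac14,4))$, and $T\leq\la^K$ is a positive integer, then
\begin{equation}\label{e:discrete}
e^{-iT\sigma H_\omega}\chi(-\Delta/\la^2)=\mc J^*W^T\mc J\chi(-\Delta/\la^2)+\negl_{L^2\to L^2}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{l:packets}(i), (ii) and Schur's test, and the second from $u\geq0$. By~\eqref{e:calculus}, there is $\chi_1\in C_c^\infty((\frac14,4))$ such that
$$
(1-\chi_1(-\Delta/\la^2))e^{-itH_\omega}\chi(-\Delta/\la^2)=\negl
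$$
uniformly in $t\in\R$. The range of $\mc J\chi_1(-\Delta/\la^2)$ lies in $\ell^2(\mc A)$. We may therefore replace $\bU[V_\omega]$ by $W$ at each of the $T$ steps.
\end{proof}

Let $\be_a$ be the standard basis vectors. We will only need $W^T\be_a$ for $|x_a|\leq\la$ and $T\leq\la^K$, and these vectors do not change if $\mc A$ is restricted to $|x_a|\leq\la^{K+2}$. \emph{We make this restriction in \S\S\ref{s:typical}--\ref{s:decay}}, so that $|\mc A|\leq\la^C$.

\section{Typical potentials}\label{s:typical}
\subsection{Cancellation along lines}
Tile $\R^d$ by cubes of side $L:=M^{12}$. A \emph{block} is the set of sites in one of the cubes that meet $\{|x|\leq2\la^{K+2}\}$. The number $n_*$ of blocks is at most $\la^C$. Since $W$ does not depend on the variables outside the blocks, we set these to zero unless stated otherwise. For a block $B$ and a real sequence $c$, put
$$
[c]_B:=\sup_{\text{lines }\ell}\Big|\int_\ell\sum_{n\in B}c_nu_n\Big|.
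$$

\begin{lemma}\label{l:lines}
Let $|c_n|\leq C$.

\textup{(i)} If the $c_n$ are independent with mean zero, then $\mathbb P([c]_B>M^8)\leq e^{-M^3}$.

\textup{(ii)} If $c$ vanishes outside the blocks and $[c]_B\leq3M^8$ for all $B$, then
$$
\Big|\int_0^t\sum_nc_nu_n(x+2t'\xi)\,dt'\Big|\leq CM^{-4},\qquad x\in\R^d,\quad|\xi|\geq\la/2,\quad0\leq t\leq2.
$$
\end{lemma}
\begin{proof}
A line meets $O(L)$ of the supports of the $u_n$, $n\in B$. By Hoeffding's inequality, the integral over a given line exceeds $M^8/2$ in absolute value with probability at most $2e^{-cM^4}$. A net of $L^C$ lines determines the supremum up to an error of $1$. This proves (i).

The segment in (ii) has length at most $4|\xi|$, so $O(|\xi|/L)$ blocks contribute to the integral over it with respect to arclength. The $O(1)$ blocks near its endpoints contribute $O(L)$, and each of the others contributes at most $3M^8$. Divide by $2|\xi|$.
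\end{proof}

Let $\mc G$ be the set of configurations $\omega=X-iy$ on the blocks such that
$$
X_n\in\supp\mu,\qquad 0\leq y_n\leq s,\qquad [X]_B\leq3M^8\ \text{ for all }B.
$$
Lemmas~\ref{l:lines}(ii) and~\ref{l:packets}(iii) give
\begin{equation}\label{e:close}
\|(\bU[V_\omega]-\bU[V_0])\1_{\mc A}\|\lesssim M^{-4},\qquad\omega\in\mc G.
\end{equation}

\subsection{Slow variation of the momentum}
The periodic potential need not average out along lattice directions, so we modify the momentum near these directions. The next lemma is proved in Appendix~\ref{a:momentum}.

\begin{lemma}\label{l:momentum}
For each $v\in\mathbb S^{d-1}$ there is $p^\sharp\in C^\infty(\R^d;\R)$ with $|p^\sharp(\xi)-v\cdot\xi|\lesssim M^4$ and $|\nabla p^\sharp|\lesssim1$ that has the following property. If $P:=\diag(p^\sharp(\xi_a))$ on $\ell^2(\Lambda)$ and $U_0:=e^{-i\sigma(-\Delta+V_0)}$, then
$$
\|U_0^*\mc J^*P\mc JU_0-\mc J^*P\mc J\|\lesssim M^{-4}.
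$$
\end{lemma}

\begin{lemma}\label{l:weight}
For $\omega\in\mc G$ and $\tau=\pm M^{-4}$, we have $\|e^{\tau P}We^{-\tau P}\|\leq e^{M^{-7}}$.
\end{lemma}
\begin{proof}
Put $\bU=\bU[V_\omega]$, $\bU_0=\bU[V_0]$, $\Pi=\mc J\mc J^*$, and $\Pi^\perp=1-\Pi$. The commutators $[P,\bU_0]$ and $[P,\Pi]$ are $\tilde O(1)$. Expanding $e^{\tau(p^\sharp(\xi_b)-p^\sharp(\xi_a))}$ on each step and using~\eqref{e:close}, we find
$$
e^{\tau P}We^{-\tau P}=\1_{\mc A}(\bU+\tau[P,\bU_0])\1_{\mc A}+\tilde O(M^{-8}).
$$
Let $\psi\in\ell^2(\mc A)$ be a unit vector. Since $\|\bU\psi\|\leq\|\Pi\psi\|$, a second use of~\eqref{e:close} gives
$$
\|e^{\tau P}We^{-\tau P}\psi\|^2\leq1-\|\Pi^\perp\psi\|^2+2\tau\operatorname{Re}\langle[P,\bU_0]\psi,\bU_0\psi\rangle+\tilde O(M^{-8}).
$$
By Lemma~\ref{l:momentum} and the identity $\bU_0^*\bU_0=\Pi$,
\begin{align*}
\langle[P,\bU_0]\psi,\bU_0\psi\rangle&=\langle P\Pi\psi,\Pi\psi\rangle-\langle P\psi,\Pi\psi\rangle+\tilde O(M^{-4})\\
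&=-\langle\Pi^\perp\psi,[P,\Pi]\psi\rangle+\tilde O(M^{-4}).
\end{align*}
Completing the square in $\|\Pi^\perp\psi\|$ gives $\|e^{\tau P}We^{-\tau P}\|^2\leq1+\tilde O(M^{-8})$.
\end{proof}

This already rules out returns up to a time slightly beyond the scattering time.

\begin{lemma}\label{l:short}
If $|x_a|,|x_b|\leq\la/10$ and $1\leq T\leq\la r^{d+1}$, then $\E(W^T)_{ba}=\negl$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{l:W} and~\ref{l:lines}(i), we may assume that $\omega\in\mc G$. Take $v=\xi_a/|\xi_a|$, and let $\mc R$ be the set of states with $v\cdot\xi>\la/4$. A step from $\mc R$ increases $v\cdot x$ by at least $\la/3$, so every path from $a$ to $b$ leaves $\mc R$. Splitting at the first exit gives
$$
(W^T)_{ba}=\sum_{t=1}^T\be_b^*W^{T-t}\1_{\mc A\setminus\mc R}(W\1_{\mc R})^t\be_a.
$$
Outside $\mc R$ we have $p^\sharp\leq p^\sharp(\xi_a)-\la/5$. By Lemma~\ref{l:weight}, each term is bounded by $2\exp(-M^{-4}\la/5+TM^{-7})=\negl$.
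\end{proof}

\section{Complex deformation of the probability measure}\label{s:deform}
By~\eqref{e:mu}, we can write $\mu=\alpha_0\rho(t)\,dt+(1-\alpha_0)\mu'$, where $0<\alpha_0<1$, $\mu'$ is a probability measure, and $\rho$ is a probability density obtained from $\exp(-1/(1-t^2))\1_{|t|<1}$ by translation and scaling. Note that $\rho^{(j)}/\rho\in L^4(\rho\,dt)$ for all $j$. Accordingly, we generate $\omega$ by \emph{marking} each site independently with probability $\alpha_0$, and then drawing $\omega_n$ from $\rho$ at marked sites and from $\mu'$ at the others. Let $m_n\in\{0,1\}$ be the marks.

We condition on the marks and on the values at unmarked sites, and write $\mathbb P'$, $\E'$ for the conditional probability and expectation. By Lemma~\ref{l:lines}(i) and Markov's inequality, with probability $1-\negl$ these data satisfy
\begin{equation}\label{e:regular}
[m-\alpha_0]_B\leq M^8\quad\text{and}\quad\mathbb P'([\omega]_B>M^8)\leq e^{-M}\qquad\text{for all blocks }B.
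\end{equation}
We fix such data. From now on, \emph{variables} means the $\omega_n$ at marked sites of the blocks.

Let $X$ denote the real variables of a block $B$, and put $\rho_B(X):=\prod_n\rho(X_n)$. Mollify the indicator function of $\{X:[\omega]_B\leq2M^8\}$ at scale $L^{-1}$ in each coordinate, and call the result $\Xi_B$. Changing each variable by at most $L^{-1}$ changes $[\omega]_B$ by $O(1)$. Therefore
$$
0\leq\Xi_B\leq1,\quad\Xi_B\equiv1\text{ near }\{[\omega]_B\leq M^8\},\quad\supp\Xi_B\subset\{[\omega]_B\leq3M^8\},\quad|\partial^\alpha\Xi_B|\leq C_{|\alpha|}L^{|\alpha|}.
$$
Put
$$
\nu_B:=\1_{\supp\Xi_B}\rho_B\,dX,\qquad\Omega_B:=\{X-iy:X\in\supp\Xi_B\cap\supp\rho_B,\ 0\leq y_n\leq s\}.
$$
For a collection $\mc S$ of blocks, $\nu_{\mc S}$ and $\Omega_{\mc S}$ denote the products over $B\in\mc S$. We omit $\mc S$ when it contains all blocks. Thus $\nu_{\mc S}$ has mass at most $1$, and $\Omega\subset\mc G$.

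\begin{lemma}\label{l:deform}
Fix $N$ with $\la^{-N}n_*\leq1$. There are complex measures $\Et_B$ on $\Omega_B$ whose products $\Et_{\mc S}$ have the following properties.

\textup{(i)} If $F$ is entire and $|F|\leq2$ on $\Omega$ and on $\supp\mathbb P'$, then $|\Et F-\E'F|\leq C\la^{-N}n_*$.

\textup{(ii)} If $F$ is an entire function of the variables in $\mc S$, with values in a finite dimensional Hilbert space, and $I$ is any set of these variables, then
$$
\|\Et_{\mc S}F\|^2\leq e^{Cs^2|I|+\la^{-N}|\mc S|}\int\sup_{\substack{0\leq y_n\leq s\\ y_n=s\text{ for }n\in I}}\|F(X-iy)\|^2\,d\nu_{\mc S}(X).
$$
\end{lemma}

It is essential that (ii) has no additive error, and that $\Et$ does not depend on $I$.

\begin{proof}
Consider one block. Put $f:=\Xi_B\rho_B$, $N':=2N+2$, and
$$
f^y:=\sum_{j=0}^{N'}\frac{(-iy\cdot\nabla)^jf}{j!},\qquad\Et_BF:=\int F(X-is\mathbf 1)f^{s\mathbf 1}(X)\,dX,
$$
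where $\mathbf 1=(1,\dots,1)$. Let $y(t)$, $0\leq t\leq1$, be the segment from $s\1_I$ to $s\mathbf 1$. Differentiating $\int F(X-iy(t))f^{y(t)}dX$ in $t$ and integrating by parts, we obtain
\begin{equation}\label{e:stokes}
\Et_BF=\int F(X-is\1_I)f^{s\1_I}dX+\int_0^1\!\!\int F(X-iy(t))\,(i\dot y\cdot\nabla)\frac{(-iy(t)\cdot\nabla)^{N'}f}{N'!}\,dX\,dt.
\end{equation}

We estimate both densities relative to $\rho_B$. We have $\|\partial^\alpha\rho_B/\rho_B\|_{L^4(\rho_B)}\leq C_{|\alpha|}$. By~\eqref{e:regular} and H\"older's inequality,
$$
\|\partial^\alpha(f-\rho_B)/\rho_B\|_{L^2(\rho_B)}\leq C_{|\alpha|}L^{|\alpha|}e^{-M/4}=\negl.
$$
Hence, uniformly in $t$, the second density in~\eqref{e:stokes} is bounded by $\rho_B$ times a function with $L^2(\rho_B)$ norm at most $C(s|B|)^{N'+1}\leq\la^{-N-1}$. In the first density we may replace $f$ by $\rho_B$, with a negligible error. After division by $\rho_B$, the term $j=0$ equals $1$ and the other terms have mean zero. The term $j=1$ is a sum of $|I|$ independent centered variables, and has norm $O(s|I|^{1/2})$. The terms with $j\geq2$ have norm $O(s^2|I|^2)=O(s|I|^{1/2})$, because $s|B|^{3/2}\leq1$. Thus
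$$
\|f^{s\1_I}/\rho_B\|_{L^2(\rho_B)}^2\leq1+Cs^2|I|+\negl.
$$
Both densities are supported in $\supp\Xi_B$, and $y_n(t)=s$ for $n\in I$. The Cauchy--Schwarz inequality now proves (ii) for one block. The general case follows by applying this to one block after another.

For (i), use~\eqref{e:stokes} with $I=\emptyset$ to replace $\Et_B$ by integration against $\Xi_B\rho_B$, one block at a time. By (ii) with $I=\emptyset$, the integration over the other blocks is bounded by twice the supremum, so each replacement costs $O(\la^{-N})$. Finally, removing the cutoffs $\Xi_B$ costs at most $2n_*e^{-M}$.
\end{proof}

\begin{lemma}\label{l:absorb}
If $\omega\in\Omega$ and all variables have imaginary part $-s$, then $\|W\|\leq1-cs$.
\end{lemma}
\begin{proof}
We may put $\omega_n=-is\alpha_0$ outside the blocks. Let $V':=V_{\operatorname{Re}\omega}-is\alpha_0\sum_{n\in\Z^d}u_n$. By~\eqref{e:u}, $\|\bU[V']\|\leq e^{-\alpha_0c_0s}$. The difference $V_\omega-V'$ is $-is\sum(m_n-\alpha_0)u_n$, summed over the blocks. By~\eqref{e:regular} and Lemmas~\ref{l:lines}(ii) and~\ref{l:packets}(iii), we have $\|(\bU[V_\omega]-\bU[V'])\1_{\mc A}\|\lesssim sM^{-4}$. Now apply Lemma~\ref{l:W}.
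\end{proof}

\section{Averaging across slabs}\label{s:slabs}
Fix $v\in\mathbb S^{d-1}$. We call $v\cdot x$ the \emph{height} of $x$, and put
$$
h(a):=v\cdot x_a,\qquad p(a):=v\cdot\xi_a,\qquad w:=100\la.
$$
\emph{Slab $j$} is the collection $\mc S_j$ of blocks whose centers have height in $[jw+30\la,jw+70\la]$. Variables that belong to no slab are \emph{frozen}: throughout this section they have arbitrary fixed values in the sets $\Omega_B$, and all bounds are uniform in these values. By the locality of $W$,
\begin{equation}\label{e:oneslab}
\text{if $jw-20\la\leq h(a)\leq(j+1)w+20\la$, column $a$ of $W$ depends on no slab other than $\mc S_j$.}
\end{equation}

\subsection{Ordered products}
Choose $j_*$ so that $\mc S_j$ is empty for $|j|\geq j_*$. An \emph{ordered product} is a scalar function of the form
$$
F=Q_{j_*}Q_{j_*-1}\cdots Q_{-j_*},
$$
where $Q_j$ is a rectangular matrix of any finite size, is an entire function of the variables in $\mc S_j$, and satisfies $\|Q_j\|\leq1$ on $\Omega_{\mc S_j}$. We say that $Q_j$ is \emph{absorbing} if
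\begin{equation}\label{e:absorbing}
\begin{gathered}
\text{each row of $Q_j$ depends on at most $C_1\la r^{d-1}$ variables, and}\\
\|Q_j(X-is\mathbf 1)\|\leq e^{-c_1s}\ \text{ for all real }X\in\Omega_{\mc S_j}.
\end{gathered}
\end{equation}
The constants $c_1,C_1>0$ will be fixed in the proof of Lemma~\ref{l:monotone}. An ordered product with $l$ absorbing factors is given the weight $\operatorname{wt}F:=e^{-c_1sl/2}$. For a general function $F$, put
$$
\|F\|_*:=\inf\sum_k|\beta_k|\prod_i\operatorname{wt}F_{k,i},
$$
where the infimum runs over all finite representations $F=\sum_k\beta_k\prod_iF_{k,i}$ by ordered products $F_{k,i}$ and constants $\beta_k$. Clearly
$$
\|F+G\|_*\leq\|F\|_*+\|G\|_*,\qquad\|FG\|_*\leq\|F\|_*\|G\|_*.
$$
By transposition, a scalar product of contractions in the opposite order is also an ordered product.

\begin{lemma}\label{l:tensor}
If $\mc S=\bigcup_j\mc S_j$, then $|\Et_{\mc S}F|\leq2\|F\|_*$.
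\end{lemma}
\begin{proof}
It suffices to treat $F=\prod_iF_i$, where $F_i$ is an ordered product with factors $Q_{i,j}$. Then $F=\mathbf Q_{j_*}\cdots\mathbf Q_{-j_*}$ with $\mathbf Q_j:=\bigotimes_iQ_{i,j}$, and $\Et_{\mc S}F$ is the product of the matrices $\Et_{\mc S_j}\mathbf Q_j$.

Fix $j$. After permuting the tensor factors, write $\mathbf Q_j=\mathbf A\otimes\mathbf B$, where $\mathbf A$ is the tensor product of the $g\geq0$ absorbing factors. Each row $\mathbf A_\alpha$ of $\mathbf A$ depends on a set $I_\alpha$ of at most $gC_1\la r^{d-1}$ variables. Let $\Psi$ be a unit vector. If $X-iy\in\Omega_{\mc S_j}$ and $y_n=s$ for $n\in I_\alpha$, then, since $\|\mathbf B\|\leq1$,
$$
\|(\mathbf A_\alpha\otimes\mathbf B)(X-iy)\Psi\|\leq\|(\mathbf A_\alpha(X-is\mathbf 1)\otimes\operatorname{Id})\Psi\|.
$$
Apply Lemma~\ref{l:deform}(ii) with $I=I_\alpha$, and sum over $\alpha$. Since $s^2\la r^{d-1}=s/r$, this gives
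$$
\|\Et_{\mc S_j}\mathbf Q_j\Psi\|^2\leq e^{Cgs/r+\la^{-N}|\mc S_j|}\int\|\mathbf A(X-is\mathbf 1)\|^2d\nu_{\mc S_j}\leq e^{-c_1sg+\la^{-N}|\mc S_j|}.
$$
Take square roots and multiply over $j$.
\end{proof}

\subsection{Monotone paths}
Put $\kappa:=M^6$, $\gamma:=c_1s/600$, and define subsets of $\mc A$ by
$$
\mc R_-:=\{p<-\kappa\},\qquad\mc R_0:=\{\kappa<p<\tfrac\la4-\kappa\},\qquad\mc R_+:=\{p>\tfrac\la4+\kappa\}.
$$
For $z\in\mathbb C^{\mc A}$, let $W_z:=W\diag(z_a)$.

\begin{lemma}\label{l:monotone}
Let $\mc R$ be one of $\mc R_-,\mc R_0,\mc R_+$. Suppose that $|z_a|\leq e^{-Mp(a)^{-2}}$ on $\mc R$, and put $Z:=\1_{\mc R}W_z\1_{\mc R}$. Then for all $a,b\in\mc R$ and all integers $t\geq0$,
$$
\|(Z^t)_{ba}\|_*\leq\la^C,\qquad\text{and}\qquad\|(Z^t)_{ba}\|_*\leq\la^Ce^{-\gamma t}\ \text{ if }\mc R=\mc R_+.
$$
\end{lemma}
\begin{proof}
Replacing $v$ by $-v$ only reverses the order of the slabs, so we may assume that $p>\kappa$ on $\mc R$. Every step in $\mc R$ then increases the height, so all the sums of powers below are finite. We will estimate $G:=\sum_{l\geq0}(Z^l)_{ba}$. This suffices: for $n$ large, $(Z^t)_{ba}$ is the average over the $n$th roots of unity $\varsigma$ of $\varsigma^{-t}\sum_l((\varsigma Z)^l)_{ba}$, and $\varsigma z$ satisfies the same hypothesis as $z$.

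Let $j_1$ be the least integer with $j_1w\geq h(a)+20\la$, and let $j_2$ be the greatest integer with $j_2w\leq h(b)-20\la$. We claim that
\begin{equation}\label{e:G}
\|G\|_*\leq\la^C,\qquad\text{and}\qquad\|G\|_*\leq\la^Ce^{-c_1s(j_2-j_1)/2}\ \text{ if }\mc R=\mc R_+.
\end{equation}
In $\mc R_+$ each step gains height at least $\la/3$, so $(Z^t)_{ba}$ vanishes identically unless $j_2-j_1\geq t/300-3$. Hence~\eqref{e:G} implies the lemma. If $j_2<j_1$, then $G$ depends only on slab $j_1-1$ by~\eqref{e:oneslab}, and $|G|\leq|\mc A|$, so~\eqref{e:G} holds. We now assume that $j_1\leq j_2$.

\medskip\noindent\textbf{Step 1: smooth cuts.}
We cut paths near the heights $jw$, $j_1\leq j\leq j_2$. A sharp cut need not give contractive factors, so we use a gradual one. Let $\theta_0(t):=\frac\pi2\min(1,\max(0,t))$, and define functions on $\mc R$ by
$$
\zeta_j:=\frac{h-jw}{p},\qquad\vartheta_j:=\theta_0(\zeta_j),\qquad\vartheta_j^-:=\theta_0(\zeta_j-2\sigma).
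$$
For a step $a'\to b'$ in $\mc R$, we have $\zeta_j(b')-2\sigma=\zeta_j(a')+O(r\langle\zeta_j(a')\rangle/p(a'))$. Since $r/\kappa\to0$, it follows that
\begin{equation}\label{e:angles}
\begin{aligned}
\zeta_j(a')\leq-\tfrac12&\implies\vartheta_j(a')=\vartheta_j^-(b')=0,\\
\zeta_j(a')>-\tfrac12&\implies\zeta_j(b')\geq\tfrac54,\\
\zeta_j(a')\geq\tfrac54&\implies\vartheta_j(a')=\vartheta_j^-(b')=\tfrac\pi2.
\end{aligned}
\end{equation}
In particular, $\vartheta_j(a')-\vartheta_j^-(b')=O(r/p(a'))$, and this difference is nonzero for at most one $j$. Define $Z'$ to vanish except on steps, where
\begin{equation}\label{e:Zprime}
Z'_{b'a'}:=Z_{b'a'}\prod_{j=j_1}^{j_2}\frac1{\cos(\vartheta_j(a')-\vartheta_j^-(b'))}.
\end{equation}
Then $Z'=W'\diag(z_a)$, where $W'$ differs from $W_{\mc R}:=\1_{\mc R}W\1_{\mc R}$ by entries of size $\tilde O(p^{-2})$. The entries of $W'^*W'-W_{\mc R}^*W_{\mc R}$ are $\tilde O(p^{-2})$, and vanish at distance more than $Cr$ from the diagonal. Hence $W'^*W'\leq\diag(1+Mp^{-2})$. By the hypothesis on $z$, we conclude that $\|Z'\|\leq1$ on $\Omega$.

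\medskip\noindent\textbf{Step 2: an exact factorization.}
Let $\mathsf S_j,\mathsf C_j,\mathsf S_j^-,\mathsf C_j^-$ denote multiplication by $\sin\vartheta_j$, $\cos\vartheta_j$, $\sin\vartheta_j^-$, $\cos\vartheta_j^-$. Let $\Pi_j$ be the projection onto the states with height in $[jw-\la,jw+18\la]$. Define a column, matrices and a row by
\begin{align*}
Q_{j_1-1}&:=\Pi_{j_1}\mathsf S_{j_1}\sum_{l\geq0}(Z'\mathsf C_{j_1})^l\be_a,\\
Q_j&:=\Pi_{j+1}\mathsf S_{j+1}\sum_{l\geq0}(\mathsf S_j^-Z'\mathsf C_{j+1})^l\mathsf C_j^-\Pi_j,\qquad j_1\leq j<j_2,\\
Q_{j_2}&:=\be_b^*\sum_{l\geq0}(\mathsf S_{j_2}^-Z')^l\mathsf C_{j_2}^-\Pi_{j_2}.
\end{align*}
Heights increase along paths, and $\mathsf C_j$ vanishes above height $jw+2\la$. So~\eqref{e:oneslab} shows that each $Q_j$ depends only on slab $j$. We claim that
\begin{equation}\label{e:factor}
G=Q_{j_2}Q_{j_2-1}\cdots Q_{j_1-1}.
\end{equation}

The right side is a sum over paths $a=a_0\to\dots\to a_l=b$ in $\mc R$, together with a choice, for each $j$, of an index $i$ at which the path passes from $Q_{j-1}$ to $Q_j$. This passage carries the factor $\sin\vartheta_j(a_i)\cos\vartheta_j^-(a_i)$. Let $k$ be the first index with $\zeta_j(a_k)>-\frac12$. By the choice of $j_1$ and $j_2$, we have $0<k<l$. By~\eqref{e:angles}, the factor vanishes unless $i\in\{k,k+1\}$. Both $a_k$ and $a_{k+1}$ have height in $[jw-\la,jw+18\la]$. Thus $\Pi_j$ imposes no restriction, and the choices for different $j$ are independent. Using~\eqref{e:angles} again, the product of all factors that involve $\vartheta_j$ or $\vartheta_j^-$ equals
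$$
\sin\vartheta_j(a_k)\sin\vartheta_j^-(a_{k+1})\ \text{ if }i=k,\qquad\cos\vartheta_j(a_k)\cos\vartheta_j^-(a_{k+1})\ \text{ if }i=k+1.
$$
The sum of these is $\cos(\vartheta_j(a_k)-\vartheta_j^-(a_{k+1}))$. It cancels the only nontrivial factor that~\eqref{e:Zprime} assigns to the path for this $j$. This proves~\eqref{e:factor}.

\medskip\noindent\textbf{Step 3: contractivity.}
The two end factors have norm at most $|\mc A|$. For $j_1\leq j<j_2$ and a vector $f$, let $\psi$ solve
\begin{equation}\label{e:psi}
\psi=\mathsf C_j^-\Pi_jf+\mathsf S_j^-Z'\psi',\qquad\psi':=\mathsf C_{j+1}\psi,
\end{equation}
so that $Q_jf=\Pi_{j+1}\mathsf S_{j+1}\psi$. The Cauchy--Schwarz inequality at each state gives $\|\psi\|^2\leq\|f\|^2+\|Z'\psi'\|^2$. Since $\|\psi\|^2=\|\psi'\|^2+\|\mathsf S_{j+1}\psi\|^2$, we obtain
\begin{equation}\label{e:flux}
\|Q_jf\|^2\leq\|f\|^2-\langle\mc D\psi',\psi'\rangle,\qquad\mc D:=1-Z'^*Z'\geq0.
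\end{equation}
Hence $\|Q_j\|\leq1$, which proves the first bound in~\eqref{e:G}.

\medskip\noindent\textbf{Step 4: absorption.}
Let $\mc R=\mc R_+$ and $j_1\leq j<j_2$. It remains to check~\eqref{e:absorbing}. The paths in $Q_j$ now have $O(1)$ steps. Those ending at a state $b'$ stay within $O(r)$ of the backward free trajectory of $b'$. Thus row $b'$ depends only on the variables in a tube of length $O(\la)$ and radius $O(r)$. This determines $C_1$.

Suppose now that all variables of slab $j$ have imaginary part $-s$. Choose real functions $\theta_1,\theta_2$ of the height, with Lipschitz constant $O(\la^{-1})$, such that $\theta_1^2+\theta_2^2=1$ and
$$
\theta_1\equiv1\text{ on }[jw+45\la,jw+55\la],\qquad\supp\theta_1\subset[jw+40\la,jw+60\la].
$$
The columns of $W$ over $\supp\theta_1$ involve only variables of slab $j$, and no frozen ones. Lemma~\ref{l:absorb} therefore gives $\|Z'\theta_1\psi'\|\leq(1-cs+\tilde O(\la^{-2}))\|\theta_1\psi'\|$. The matrix $\mc D-\sum_k\theta_k\mc D\theta_k$ has entries $\frac12\mc D_{a'a''}\sum_k|\theta_k(a')-\theta_k(a'')|^2$, which vanish for $|a'-a''|>Cr$. Its norm is thus $\tilde O(\la^{-2})$. Since $\mc D\geq0$,
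$$
\langle\mc D\psi',\psi'\rangle\geq cs\|\theta_1\psi'\|^2-\tilde O(\la^{-2})\|\psi'\|^2.
$$
As the paths have $O(1)$ steps, $\|\psi'\|\leq C\|f\|$. No step can jump over the region where $\theta_1\equiv1$. So~\eqref{e:psi} expresses $\psi$ above this region through $O(1)$ contractions applied to $\psi$ on the region, where $\psi=\theta_1\psi'$. Hence $\|Q_jf\|\leq C\|\theta_1\psi'\|$. Inserting these bounds in~\eqref{e:flux} gives
$$
(1+cs)\|Q_jf\|^2\leq(1+\tilde O(\la^{-2}))\|f\|^2.
$$
This is the second condition in~\eqref{e:absorbing}, for a suitable $c_1>0$.
\end{proof}

\section{Decay of the averaged propagator}\label{s:decay}
\subsection{The damped propagator}
We keep the notation of \S\ref{s:slabs}, and put
\begin{gather*}
\mc C:=\mc A\setminus(\mc R_-\cup\mc R_0\cup\mc R_+),\qquad\mc B:=\{|p|\leq2\kappa\}\cup\{|p-\tfrac\la4|\leq2\kappa\}\supset\mc C,\\
\Gamma_v:=\gamma\1_{\mc A\setminus\mc R_+}+M^{-7}\1_{\mc B}+Mp^{-2}\1_{\{|p|>\kappa\}}.
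\end{gather*}
The first term of $\Gamma_v$ supplies decay where Lemma~\ref{l:monotone} gives none. The second penalizes passages between the three regions, and the third is required by Lemma~\ref{l:monotone}.

\begin{lemma}\label{l:barrier}
Suppose that $|z|\leq e^{-\Gamma_v}$ on $\mc A$. Let $a\in\mc C$, $1\leq t\leq M^8$, and $F:=((W_z\1_{\mc B})^t)_{ba}$. Then $\|F\|_*\leq1$. If $t=M^8$ or $b\notin\mc B$, then $\|F\|_*\leq e^{-M/2}$.
\end{lemma}
Here and below, $M^8$ is rounded up when it denotes a number of steps.
\begin{proof}
The $l$th state of a path from $a$ lies within $Crl^2\leq\la$ of $\Phi^la$. Let $\pi_l$ be the projection onto the states with height within $\la$ of $h_l:=h(a)+2\sigma lp(a)$. Then
$$
F=\be_b^*(W_z\1_{\mc B}\pi_{t-1})\cdots(W_z\1_{\mc B}\pi_0)\be_a.
$$
By~\eqref{e:oneslab}, the factor containing $\pi_l$ depends only on slab $\lfloor h_l/w\rfloor$, and this index is monotone in $l$. Grouping the factors by slab, we see that $\|F\|_*$ is at most the product of their maximal norms on $\Omega$. Each norm is at most $\exp(-M^{-7}/2)$. This proves the first claim and the case $t=M^8$.

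We may also conjugate every factor by $e^{\pm M^{-4}P}$. The conjugated factors are contractions by Lemma~\ref{l:weight}, so
$$
\|F\|_*\leq\exp(-M^{-4}|p^\sharp(\xi_b)-p^\sharp(\xi_a)|).
$$
If $b\notin\mc B$, then $|p(b)-p(a)|\geq\kappa$, and hence $|p^\sharp(\xi_b)-p^\sharp(\xi_a)|\geq M^6/2$.
\end{proof}

\begin{lemma}\label{l:damped}
If $|z|\leq e^{-\Gamma_v}$ on $\mc A$ and $1\leq T\leq\la^K$, then $|\Et(W_z^T)_{ba}|\leq\la^Ce^{-\gamma T}$ for all $a,b\in\mc A$.
\end{lemma}
\begin{proof}
Divide each path of length $T$ into \emph{legs} as follows. A leg that starts outside $\mc C$ is \emph{free}, and ends on first reaching $\mc C$. A leg that starts in $\mc C$ is a \emph{barrier leg}, and ends on first leaving $\mc B$ or after $M^8$ steps, whichever comes first. The last leg may be cut short at time $T$. Since $p$ changes by at most $r$ in a step, all states of a free leg except the last lie in a single one of the sets $\mc R_-,\mc R_0,\mc R_+$.

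Group the paths according to the endpoints $a=a_0,a_1,\dots,a_k=b$ and the durations $t_1,\dots,t_k$ of their legs. For each $k$ there are at most $(T|\mc A|)^k$ groups. Each contributes
\begin{equation}\label{e:legs}
\prod_{i=1}^k\big((W_z\1_{\mc X_i})^{t_i}\big)_{a_ia_{i-1}}
\end{equation}
to $(W_z^T)_{ba}$. Here $\mc X_i=\mc B$ for a barrier leg, and $\mc X_i$ is the region containing $a_{i-1}$ for a free leg.

The factor of a free leg is $\sum_{b'\in\mc X_i}(W_z)_{a_ib'}(Z^{t_i-1})_{b'a_{i-1}}$, with $Z=\1_{\mc X_i}W_z\1_{\mc X_i}$. Each entry of $W_z$ depends on at most one slab, so it has $\|\cdot\|_*\leq2$. Apply Lemma~\ref{l:monotone}, to $z$ in $\mc R_+$ and to $e^\gamma z$ in the other two regions. This bounds the factor by $\la^Ce^{-\gamma t_i}$ in $\|\cdot\|_*$. Since $\gamma M^8\to0$, Lemma~\ref{l:barrier} gives the same bound for a barrier leg, with an extra factor $e^{-M/2}$ unless it is the last leg.

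No two consecutive legs are free, so at least $(k-2)/2$ of the first $k-1$ legs are barrier legs. Summing~\eqref{e:legs} over all groups, we obtain
$$
\|(W_z^T)_{ba}\|_*\leq e^{-\gamma T}\sum_{k\geq1}\la^{Ck}e^{-M\max(k-2,0)/4}\leq\la^{C'}e^{-\gamma T},
$$
uniformly in the frozen variables. Apply Lemma~\ref{l:tensor} to the slabs, and then Lemma~\ref{l:deform}(ii) with $I=\emptyset$ to the frozen blocks.
\end{proof}

\subsection{Removing the damping}
\begin{proposition}\label{p:long}
If $\la r^{d+1}\leq T\leq\la^K$, then $\E(W^T)_{ba}=\negl$, uniformly in $T$ and in $a,b\in\mc A$.
\end{proposition}
\begin{proof}
The function $\mc F(z):=\Et(W_z^T)_{ba}$ is a homogeneous polynomial of degree $T$, and it does not depend on $v$. We may assume that $\mc F\not\equiv0$. By the three lines theorem,
$$
\mc M(\Gamma):=\log\max\{|\mc F(z)|:|z|\leq e^{-\Gamma}\text{ on }\mc A\}
$$
is a convex function of $\Gamma\in\R^{\mc A}$. Let $\bar\Gamma$ be the average of $\Gamma_v$ over $v\in\mathbb S^{d-1}$. Jensen's inequality and Lemma~\ref{l:damped} give $\mc M(\bar\Gamma)\leq C\log\la-\gamma T$.

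Let $\la/2\leq|\xi|\leq2\la$, and let $v$ be uniformly distributed on the sphere. Then $v\cdot\xi>\la/3$ with probability at least $2c_2$, where $c_2=c_2(d)>0$. Since $d\geq2$, the variable $v\cdot\xi$ has a density bounded by $C/\la$ on $[-\la/3,\la/3]$. Therefore
$$
\bar\Gamma\leq(1-2c_2)\gamma+\frac{CM^{-7}\kappa}\la+\frac{CM}{\kappa\la}\leq(1-2c_2)\gamma+\frac C{M\la}\leq(1-c_2)\gamma.
$$
In the last inequality we used $\gamma=c\la^{-1}r^{-d}$ and $M\geq r^{d+1}$. Evaluating $\mc F$ at $z\equiv e^{-(1-c_2)\gamma}$ and using homogeneity, we find
$$
|\Et(W^T)_{ba}|\leq\la^Ce^{-c_2\gamma T}\leq\la^Ce^{-cr}.
$$
By Lemma~\ref{l:W}, $\|W^T\|\leq2$ on $\Omega$ and almost surely. So Lemma~\ref{l:deform}(i) gives $\E'(W^T)_{ba}=O(\la^{-N}n_*)$ whenever~\eqref{e:regular} holds. The probability that~\eqref{e:regular} fails is $\negl$, and $N$ is arbitrary.
\end{proof}

\section{Completion of the proofs}\label{s:completion}
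For $1\leq t\leq\la^K$, write $t=T\sigma$ with $T=\lfloor t\rfloor$ and $\sigma\in[1,2]$. Negative times are handled by complex conjugation.

\begin{proof}[Proof of Theorem~\ref{t:propagator}]
Choose $\e$ so that $(d+2)\e\leq\delta$. Before the restriction on $x_a$ is imposed, the matrix $\E W^T$ is invariant under integer translations in $x$, and has at most $\la^C$ nonzero entries in each row and column. The entries in the columns with $x_a=0$ are $\negl$ by Proposition~\ref{p:long}. Hence $\|\E W^T\|=\negl$, and the theorem follows from~\eqref{e:discrete}.
\end{proof}

Fix $\varphi$ with $\hat\varphi\in C_c^\infty((-2,2))$ and $\hat\varphi\equiv1$ on $[-1,1]$, where $\hat\varphi(t)=\int e^{-itE}\varphi(E)\,dE$. Bounded times are covered by the following deterministic lemma, which is proved in Appendix~\ref{a:smoothed}. The convolution is in $E$.

\begin{lemma}\label{l:smoothed}
For all $J$ and $R$, uniformly in $\omega$ and in $|x-y|\leq R$, as $E\to\infty$,
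$$
(\varphi*e_\omega)(E;x,y)=\sum_{j<J}k_j(x,y)\partial_E^je^0(E;x,y)+O(E^{\frac{d-J}2}).
$$
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{t:spectral} and~\ref{t:ids}]
By stationarity, we may assume that $x$ and $y$ are bounded. Let $E=\la^2$ and $f:=\1_{[0,\infty)}-\varphi*\1_{[0,\infty)}$. The function $f$ is bounded and rapidly decreasing. By Lemma~\ref{l:smoothed}, Theorem~\ref{t:spectral} follows if we show that, for every $K$,
\begin{equation}\label{e:goal}
\E\langle f(E-H_\omega)\delta_y,\delta_x\rangle=O(\la^{d-K}).
\end{equation}

Take $\chi_0,\chi\in C_c^\infty((\frac14,4);\R)$ with $\chi_0\equiv1$ near $1$ and $\chi\equiv1$ near $\supp\chi_0$. Put $g_x:=\chi(-\Delta/\la^2)\delta_x$, so that $\|g_x\|^2\leq C\la^d$. The decay of $f$ and~\eqref{e:calculus} give
$$
f(E-H_\omega)(1-\chi_0^2(H_\omega/\la^2))=\negl_{H^{-d}\to H^d},\qquad\chi_0(H_\omega/\la^2)(\delta_x-g_x)=\negl_{L^2}.
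$$
We may therefore replace $\delta_x,\delta_y$ by $g_x,g_y$ in~\eqref{e:goal}. The vector $\mc Jg_x$ is supported where $\la/2\leq|\xi_a|\leq2\la$, and $|(\mc Jg_x)_a|\leq C_N\langle x_a-x\rangle^{-N}$. So~\eqref{e:discrete}, Lemma~\ref{l:short} and Proposition~\ref{p:long} imply that
\begin{equation}\label{e:alltimes}
\E\langle e^{-itH_\omega}g_y,g_x\rangle=\negl,\qquad1\leq|t|\leq\la^K.
\end{equation}

Put $T_*:=\la^K/2$. The Fourier transform of $f-f(T_*\,\cdot)$ is $(\hat\varphi(t/T_*)-\hat\varphi(t))/(it)$, which is supported in $1\leq|t|\leq\la^K$. By~\eqref{e:alltimes}, this part of $f$ contributes $\negl$.

For the remaining part, choose $f^+\in L^1$ with $f^+\geq|f|$ and $\supp\widehat{f^+}\subset[-1,1]$. A multiple of the convolution of $\langle\cdot\rangle^{-2}$ with the Fej\'er kernel will do. By the Cauchy--Schwarz inequality and~\eqref{e:alltimes},
\begin{align*}
|\E\langle f(T_*(E-H_\omega))g_y,g_x\rangle|&\leq\max_{g\in\{g_x,g_y\}}\E\langle f^+(T_*(E-H_\omega))g,g\rangle\\
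&\leq\max_{g\in\{g_x,g_y\}}\frac C{T_*}\int_{-T_*}^{T_*}|\E\langle e^{-itH_\omega}g,g\rangle|\,dt\leq C\la^{d-K}.
\end{align*}
This proves~\eqref{e:goal}, and hence Theorem~\ref{t:spectral}. For Theorem~\ref{t:ids}, apply Theorem~\ref{t:spectral} with $2J$ terms and $y=x$, use
$$
\partial_E^je^0(E;x,x)=\frac{E^{d/2-j}}{(4\pi)^{d/2}\Gamma(\frac d2+1-j)},
$$
and integrate over $[0,1]^d$.
\end{proof}

\appendix
\section{An almost conserved momentum}\label{a:momentum}
We adapt Graf's construction of a vector field in $N$-body scattering~\cite{Gr}, and then make one gauge transform of the kind used in~\cite{PS12,Ga}.

\begin{proof}[Proof of Lemma~\ref{l:momentum}]
Put $\Theta:=\{q\in2\pi\Z^d:0<|q|\leq r\}$, $R:=M^4$, and $R_j:=Rr^{(d+1)j}$. Consider the subspaces $S$ spanned by subsets of $\Theta$, including $\{0\}$, and let $\eta_S$ be the orthogonal projection of $\eta\in\R^d$ onto $S$. Let $S(\eta)$ maximize $R_{\dim S}^2-|\eta_S|^2$, with ties broken by a fixed ordering of the subspaces. Comparison with $\{0\}$ shows that every maximizer satisfies $|\eta_S|\leq R_{\dim S}$.

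We claim that if $q\in\Theta$ and $|q\cdot\eta|\leq3R$, then every maximizer $S$ contains $q$. Suppose not, and put $j=\dim S$ and $q'=q-q_S$. The Gram determinant of independent vectors of $2\pi\Z^d$ is at least $1$, so $|q'|\geq r^{1-d}$. Also $|q'\cdot\eta|\leq3R+rR_j\leq2rR_j$. Thus
$$
|\eta_{S+\R q}|^2-|\eta_S|^2=\frac{|q'\cdot\eta|^2}{|q'|^2}\leq4r^{2d}R_j^2<R_{j+1}^2-R_j^2,
$$
which contradicts maximality.

For $S\ni q$, the difference $|(\eta+q)_S|^2-|\eta_S|^2=2q\cdot\eta+|q|^2$ does not depend on $S$. Hence, if $|q\cdot\eta|\leq5R/2$, then $S(\eta+q)=S(\eta)\ni q$. In this case $Y(\eta):=\eta-\eta_{S(\eta)}$ satisfies $Y(\eta+q)=Y(\eta)$. Let $p^\sharp$ be the convolution of $v\cdot Y$ with an even mollifier at scale $R/r$, supported in the ball of that radius. Since $|Y(\eta)-\eta|\leq R_d\lesssim R$, we have $|p^\sharp(\eta)-v\cdot\eta|\lesssim R$ and $|\nabla p^\sharp|\lesssim1$. Moreover, $p^\sharp(\eta+q)=p^\sharp(\eta)$ if $q\in\Theta$ and $|q\cdot\eta|\leq3R/2$.

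By~\eqref{e:multiplier}, $\mc J^*P\mc J=\tilde p(D)$ with $\tilde p=\sum_\xi p^\sharp(\xi)\hat\phi(\cdot-\xi)^2$. For $q\in2\pi\Z^d$ we have $|\tilde p(\eta+q)-\tilde p(\eta)|\lesssim|q|$, and this difference vanishes if $q\in\Theta$ and $|q\cdot\eta|\leq R$. Write $V_0=\sum_q\hat V_qe^{iq\cdot x}$, and put
$$
\Psi:=\sum_{q\in\Theta}\hat V_qe^{iq\cdot x}\,\frac{\tilde p(D+q)-\tilde p(D)}{2q\cdot D+|q|^2}.
$$
Then $\|\Psi\|\lesssim R^{-1}$. Since the $\hat V_q$ decay rapidly,
$$
[-\Delta+V_0,\tilde p(D)+\Psi]=[V_0,\Psi]+\negl=\tilde O(R^{-1}).
$$
Integrating this relation along the evolution up to time $\sigma$ proves the lemma.
\end{proof}

\section{The smoothed spectral function}\label{a:smoothed}
The form~\eqref{e:kernel} of the propagator is classical; compare~\cite{Fu}. We include the argument in order to have uniformity in the potential.

\begin{proof}[Proof of Lemma~\ref{l:smoothed}]
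Let $b(t,\cdot,\eta)$ be the value at $\varsigma=1$ of the solution of
$$
i\partial_\varsigma f=t\big(-\Delta+V_\omega(\cdot+\varsigma\eta)\big)f,\qquad f|_{\varsigma=0}=1.
$$
Write $1$ as a sum of integer translates of a function in $C_c^\infty$, and apply the proof of Lemma~\ref{l:schwartz} to this equation and to its derivatives in $(t,\eta)$. This shows that $b$ is smooth, with all derivatives bounded when $t$ is bounded. A Galilean transformation gives
$$
e^{-itH_\omega}e^{i\xi\cdot x}=e^{i\xi\cdot x-it|\xi|^2}c(t,x,2t\xi),\qquad c(t,x,\eta):=b(t,x-\eta,\eta).
$$
In the resulting oscillatory integral for the kernel, substitute $\eta=2t\xi$ and complete the square. For $t\neq0$, we get
\begin{equation}\label{e:kernel}
e^{-itH_\omega}(x,y)=(4\pi it)^{-\frac d2}e^{\frac{i|x-y|^2}{4t}}k(t,x,y),\qquad k(t,x,y):=(e^{-it\Delta_\eta}c)(t,x,x-y).
\end{equation}
The same partition of unity shows that $k$ is smooth across $t=0$, with uniformly bounded derivatives for $|t|\leq2$. It satisfies $k(0,x,y)=1$ and $(t\partial_t+(x-y)\cdot\nabla_x)k=it(\Delta_x-V_\omega)k$. Its Taylor series is therefore $\sum_jk_j(it)^j$, with $k_j$ as in~\eqref{e:heat}.

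Given $N$, take $J'\geq\max(J,2N+d+2)$, and put
$$
\mc E:=\varphi*e_\omega-\sum_{j<J'}k_j\,\partial_E^j(\varphi*e^0).
$$
On $t\neq0$, the Fourier transform of $\mc E$ coincides with
$$
\hat g(t):=\frac{\hat\varphi(t)}{it}\,(4\pi it)^{-\frac d2}e^{\frac{i|x-y|^2}{4t}}\Big(k-\sum_{j<J'}k_j(it)^j\Big).
$$
This function is uniformly bounded in $C_c^N((-2,2))$, so $g(E)=O(\langle E\rangle^{-N})$. The difference $\mc E-g$ has Fourier transform supported at $0$, so it is a polynomial. It tends to zero as $E\to-\infty$, and therefore vanishes.

Finally, $\partial_E^je^0=O(E^{(d-j)/2})$ for $|x-y|\leq R$ and $E\geq1$. All moments of $\varphi$ of positive order vanish, so Taylor's theorem gives $\partial_E^j(\varphi*e^0)=\partial_E^je^0+O(E^{-\infty})$. The terms with $J\leq j<J'$ are $O(E^{(d-J)/2})$. Taking $N$ large completes the proof.
\end{proof}

\end{document}
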